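\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem*{ntt}{Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*,label=\textnormal{(\roman*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\uhp}{\mathfrak{h}}
\newcommand{\FD}{\mathscr{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\hei}{\mathrm{ht}}
\newcommand{\rtd}{\mathrm{rd}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ddb}{i\partial\bar\partial}
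\newcommand{\step}[1]{\medskip\noindent$\bullet$~\underline{Step #1}:}

\begin{document}

\title[On $abc$ and degrees of points on modular curves]{On the $abc$-conjecture and degrees of points on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$, $E'$ be isogenous elliptic curves over a number field of degree $n$. We show that they are linked by an isogeny of degree
\[ \ll \big(n\,(1+\sigma(E))\big)^{\kappa}, \]
where $\kappa$ is absolute and $\sigma(E)$ is the ratio of the two sides of the $abc$-inequality, discriminant included, for the Legendre parameter of $E$. Assuming the uniform $abc$-conjecture for number fields, with any exponent, we deduce that non-CM points of $Y_0(N)$ have degree $\gg N^{1/\kappa}$. The same assumption then gives the Zilber--Pink conjecture for all subvarieties of $Y(1)^m$, and Elkies' conjecture on $\Q$-curves.
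\end{abstract}
\maketitle

\section{Introduction}
Granville and Stark \cite{GS} proved that the uniform $abc$-conjecture forces singular moduli to have large degree. Their argument has two halves. By class field theory, a singular modulus generates a field of small root discriminant, so $abc$ bounds its height; and a singular modulus of small height has many conjugates. T\'afula \cite{Taf} turned the second half into an asymptotic formula for $\frac{L'}{L}(1,\chi_D)$, and showed that weaker kinds of uniformity suffice. Landau--Siegel zeros have since been excluded by a different method \cite{OAI,Gra}.

For the remaining points of modular curves the question is open. One expects that, for some $c>0$,
\begin{equation}\label{sgh}
 [\Q(x):\Q]\gg N^{c}\qquad\text{for every non-CM point } x\in Y_0(N)(\Qb).
\end{equation}
This is the strong Galois orbit hypothesis considered by Pila \cite{Pil17,Pil22}, and it would supply the arithmetic input missing from the Zilber--Pink conjecture for $Y(1)^m$. It is not even known that the degree tends to infinity with $N$ (see \cite[Hypothesis 3]{Bou}). Class field theory does not describe these points, and Habegger and Pila \cite[\S1]{HP16} remark that it is unclear whether a Riemann hypothesis would help. In this paper we find a substitute for class field theory, and deduce \eqref{sgh} from $abc$.

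Write an elliptic curve $E/\Qb$ as $y^2=x(x-1)(x-\lambda)$, let $K=\Q(\lambda)$, and put
\[ \sigma(E):=\frac{\hei([\lambda:1-\lambda:-1])}{1+\mathcal{N}_K([\lambda:1-\lambda:-1])+\log(\rtd_K)} . \]
The height, conductor and root discriminant are recalled in subsection \ref{sshts}. This ratio does not depend on the choice of $\lambda$, and uniform $abc$ predicts that it is bounded. Our main result is unconditional.

\begin{thm}\label{thmiso}
 There is an absolute constant $\kappa$ with the following property. If $E$, $E'$ are elliptic curves over a number field of degree $n$ which are isogenous over $\Qb$, then there is an isogeny between them of degree
 \[ N\ll \big(n\,(1+\sigma(E))\big)^{\kappa}. \]
\end{thm}

The isogeny theorem of Masser and W\"ustholz \cite{MW}, in the form due to Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{GR}, gives
\begin{equation}\label{mw}
 N\ll n^2\big(1+\hei(j(E))+\log n\big)^2 .
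\end{equation}
Since $\sigma(E)\ll 1+\hei(j(E))$, Theorem \ref{thmiso} strengthens \eqref{mw} apart from the exponent, by dividing the height by the logarithmic conductor and root discriminant. For instance, it bounds $N$ in terms of $n$ and $\varepsilon$ alone whenever $\log(\rtd_{\Q(j(E))})\geq\varepsilon\,\hei(j(E))$.

The proof combines \eqref{mw} with the next theorem. Let $\mathcal{R}(\lambda)$ be the sum of $\log\ell$ over the primes $\ell$ which ramify in $\Q(\lambda)$, or lie below a place where $\lambda$ and $1-\lambda$ are not both units.

\begin{thm}\label{thmdisc}
 There are absolute constants $\delta,C,p_0>0$ with the following property. Let $p\geq p_0$ be prime, and let $E$, $E'$ be elliptic curves over a number field $F$ of degree $n$, with invariants $j$, $j'$. Suppose that $E[p]\simeq E'[p]$ as $\Gal(\Qb/F)$-modules, and that there is no isogeny $E\to E'$ over $\Qb$ of degree less than $p$. Then a Legendre parameter $\lambda$ of $E$ satisfies
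 \[ \mathcal{R}(\lambda)\ll n^5\Big(p^{-\delta}\big(\hei(j)+\hei(j')\big)+p^{C}\Big). \]
\end{thm}

An isogeny of degree $N$ gives such an isomorphism for \emph{every} prime $p\nmid N$. We may therefore take $p$ large compared with $n$ but very small compared with $N$, which makes the term $p^C$ harmless.

\subsection{Main corollaries}
The corollaries are conditional. Their hypothesis, Conjecture \ref{abc} below, is the uniform $abc$-conjecture with an unspecified exponent. It follows from the weakest of the three versions in \cite{Taf}, called $O$-weak uniform $abc$ there.

\begin{cor}\label{MC1}
 Assume Conjecture \ref{abc}. Then:
 \begin{enumerate}
  \item Every non-CM point of $Y_0(N)$ has degree $\gg N^{1/\kappa}$.
  \item The Zilber--Pink conjecture holds for $Y(1)^m$, for every $m$. That is, a subvariety $V$ over $\C$, of any dimension, of a special subvariety $S\subseteq Y(1)^m$ contains only finitely many maximal subvarieties that are atypical for $V$ in $S$.
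  \item For fixed $d$ and large $N$, every point of degree at most $d$ on the Atkin--Lehner quotient $X_0^*(N)$ is a cusp or a CM point.
 \end{enumerate}
\end{cor}

In (ii), \emph{atypical} means a component of some $V\cap S'$, with $S'\subseteq S$ special, of dimension greater than $\dim V+\dim S'-\dim S$. Part (iii) for $d=1$ is a conjecture of Elkies \cite{Elk}. When the degree is bounded, less is needed:

\begin{cor}\label{MC2}
 Fix $d$, and assume Conjecture \ref{abc} only for fields of degree at most $6d$. Then:
 \begin{enumerate}
  \item For large $N$, the curve $Y_0(N)$ has no non-CM point of degree at most $d$.
  \item For each large prime $p$, the pairs of geometrically non-isogenous elliptic curves with isomorphic $p$-torsion over fields of degree at most $d$ have only finitely many pairs of $j$-invariants.
 \end{enumerate}
\end{cor}

\subsection{Earlier work}
The Zilber--Pink conjecture in $Y(1)^m$ is known for asymmetric curves by Habegger--Pila \cite{HP12}, for curves through $(\infty,\dots,\infty)$ by Daw--Orr \cite{DO}, and for all curves in $Y(1)^3$ by Papas \cite{Pap}. To our knowledge it is open for curves in $Y(1)^4$. A bound for isogenies depending only on the degree of the field is derived in \cite{BL} from a conjecture of Bombieri--Lang type. We know of no earlier derivation of \eqref{sgh} from a standard conjecture.

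Bounds for torsion in terms of the Szpiro ratio go back to Frey and to Hindry--Silverman \cite{HS}; see \cite{GG} for abelian varieties. That ratio has only the conductor in its denominator, so $abc$ bounds it only over a fixed field. The difficulty addressed here is the discriminant.

Our geometric input comes from the proof of the geometric Frey--Mazur conjecture by Bakker and Tsimerman \cite{BT}. Building on Hwang--To \cite{HT}, they bound the multiplicity of curves along diagonals in powers of $X(p)$, and they observe that these diagonals cluster only near cusps and near Hecke curves or their conjugates. We prove a pointwise form of this principle with a power saving, which produces modular forms of bounded weight vanishing to order $p^\delta$ along the diagonals (section \ref{secan}). At a ramified prime, a point is congruent to one of its conjugates, so these forms are highly divisible there. The product formula then gives Theorem \ref{thmdisc} (section \ref{secar}). We make no attempt to optimize $\delta$ or $\kappa$.

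\begin{ntt}
 Constants implied by $\ll$ and $O(\cdot)$ are absolute, except in the corollaries and their proofs. Inequalities between $(1,1)$-forms are meant in the sense of currents. We fix a smooth function $\eta:\R\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and we view $\Qb$ inside $\C$.
\end{ntt}

\section{Definitions and notation}

\subsection{Heights and conductors}\label{sshts}
Let $K$ be a number field, with root discriminant $\rtd_K=|\Delta_K|^{1/[K:\Q]}$. We write $\hei$ for the absolute logarithmic Weil height. For $a,b,c\in K^\times$, the conductor $\mathcal{N}_K([a:b:c])$ is $[K:\Q]^{-1}\sum\log\mathrm{N}\mathfrak{p}$, summed over the primes $\mathfrak{p}$ at which $a,b,c$ do not all have the same valuation.

\begin{conj}[Uniform $abc$, any exponent]\label{abc}
 There is a constant $A$ such that, for every number field $K$ and all $a,b,c\in K^\times$ with $a+b+c=0$,
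 \[ \hei([a:b:c])\leq A\big(1+\mathcal{N}_K([a:b:c])+\log(\rtd_K)\big). \]
\end{conj}

For each place $w$ of $\Qb$, let $|\cdot|_w$ extend the usual absolute value of $\Q$. We give the set of places above a place $v$ of $K$ the mass $[K_v:\Q_v]/[K:\Q]$. Then $\int\log|\alpha|_w\,dw=0$ and $\hei(\alpha)=\int\log^+|\alpha|_w\,dw$ for $\alpha\in\Qb^\times$.

\subsection{The curve \texorpdfstring{$X(p)$}{X(p)}}\label{ssX}
Let $\uhp$ be the upper half-plane, $\FD$ the usual fundamental domain, and $p$ a large prime. Put $Y=\Gamma(p)\backslash\uhp$, with compactification $X$, and $G=\SL_2(\F_p)/\{\pm1\}$. A primitive vector $v=(a,b)^t\in\Z^2$, always taken up to sign, represents the cusp $a/b$. Its stabilizer in $G$ is the group of order $p$ fixing $v$ modulo $p$. Put
\[ y_v(\tau):=\frac{\im\tau}{|b\tau-a|^2},\qquad y(\tau):=\max_v y_v(\tau). \]
Taking the imaginary part of $(b\tau-a)(b'\bar\tau-a')$ gives
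\begin{equation}\label{ford}
 y_v(\tau)\,y_{v'}(\tau)\,\det(v,v')^2\leq 1.
\end{equation}
So $\{y>1\}\subset Y$ is a disjoint union of punctured discs around the cusps. The parameter at $\infty$ is $t=e^{2\pi i\tau/p}$, and we use its translates at the other cusps.

On $\C\smallsetminus\R$ let $\omega:=\ddb(-\log|\im\tau|)$, a form invariant under real M\"obius maps. On a product, $\omega_i$ is the pullback from the $i$-th factor and $\Omega:=\sum_i\omega_i$. A \emph{form of weight $k$ on $X^m$} is a modular form for $\Gamma(p)$ of weight $k$ in each variable.

Fix $\vartheta\in\mathrm{GL}_2(\F_p)$, put $g^*:=\vartheta g\vartheta^{-1}$, and let $G$ act on $X^2$ by
\begin{equation}\label{act}
 g(z_1,z_2):=(gz_1,\,g^*z_2).
\end{equation}
Let $\mathcal{D}_g\subset X^2\times X^2$ be the graph of $g$. A pair $\mathbf{v}=(v_1,v_2)$ of primitive vectors is \emph{compatible} if $v_2$ and $\vartheta v_1$ are proportional modulo $p$. The corresponding pair of cusps is called a \emph{corner}. Thus the corners are the pairs of cusps fixed by some $g\neq1$ (the singular bicusps of \cite{BT}). A point of $Y^2$ is \emph{exceptional} if its two elliptic curves are linked by an isogeny of degree less than $p$.

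\subsection{Integral structures}\label{ssint}
Let $\zeta=e^{2\pi i/p}$. Elliptic curves with a basis of the $p$-torsion of Weil pairing $\zeta$ have a fine moduli scheme $\mathcal{Y}$ over $\Z[\zeta,1/p]$. It is smooth, it is the normalization of the $j$-line in $Y$, and its functions over $\Q(\zeta)$ are those with $t$-expansion in $\Q(\zeta)((t))$; see \cite{KM}.

For integers $0\leq a_1,a_2<p$, not both zero, put $u=\zeta^{a_2}t^{a_1}$, $q=t^p$, and
\[ e_{a}:=2p\Bigg(\frac12-\frac{a_1}{p}+\frac{u}{1-u}+\sum_{l\geq1}\Big(\frac{q^lu}{1-q^lu}-\frac{q^lu^{-1}}{1-q^lu^{-1}}\Big)\Bigg). \]
These are the Eisenstein series of weight one for $\Gamma(p)$. They are permuted by $\SL_2(\Z)$ and by $\Gal(\Q(\zeta)/\Q)$. The coefficient of $t^l$ lies in $\Z[\zeta]$ and is $O(p^2+pl)$, so $|e_a|\ll p^3$ on $\FD$. By a theorem of Khuri-Makdisi \cite[Theorem 5.1]{Kh}, for $k\geq2$ the monomials of degree $k$ in the $e_a$ span all modular forms of weight $k$ for $\Gamma(p)$.

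\section{On modular forms vanishing along diagonals}\label{secan}
We show that there are absolute constants $\delta>0$ and $k\in12\Z$ such that the following hold for all large $p$ and all $\vartheta$, with $M:=\lceil p^\delta\rceil$.

\begin{prop}\label{Pcusp}
 If $P\in Y^2$ is not exceptional, there is a form of weight $k$ on $X^2$ which is nonzero at $P$ and vanishes to order at least $pM$ at every corner.
\end{prop}

\begin{prop}\label{Pdiag}
 If $P,P'\in Y^2$ are not exceptional, there is a form of weight $k$ on $X^4$ which is nonzero at $(P,P')$ and vanishes to order at least $M$ along $\mathcal{D}_g$ for every $g\in G$ with $gP\neq P'$.
\end{prop}

Throughout this section,
\[ T:=p^{5\delta},\qquad r:=\log T,\qquad s:=1-\frac1{\log p},\qquad y_0:=\frac{p}{4\pi}. \]
Finitely many quantities of the form $T^{O(1)}$ will occur, with exponents independent of $\delta$. We choose $\delta$ so small that all of them are less than $p^{1/4}$.

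\subsection{Lemmas}
The first lemma, a case of Siu's global generation theorem, reduces both propositions to the construction of a weight function.

\begin{lem}\label{L2}
 For every $C_0$ there is $k\in12\Z$ with the following property. Let $m\leq4$, let $\varphi:Y^m\to[-\infty,0]$ be continuous with $\ddb\varphi\geq-C_0\Omega$, and suppose $\varphi(x)>-\infty$. Then there is a form $f$ of weight $k$ on $X^m$ with $f(x)\neq0$ and $|f|^2e^{-\varphi}$ locally integrable on $X^m$.
\end{lem}
\begin{proof}
 Let $\mathcal{H}$ be the line bundle of weight one forms on $X^m$. For an integer $k_1\geq C_0$, the metric $|f|^2e^{-\varphi}\prod_i(\im\tau_i)^{k_1}$ on $\mathcal{H}^{k_1}$ has plurisubharmonic local weights on $Y^m$. They are bounded above near the boundary, so the metric extends to a semipositive singular metric on $X^m$. Its multiplier ideal $\mathcal{J}$ is trivial at $x$.

 The bundle $\mathcal{H}^{12}$ is ample and globally generated. By Nadel's vanishing theorem \cite[Chapter 5]{Dem}, the sheaves $K_{X^m}\otimes\mathcal{H}^{k_1+12a}\otimes\mathcal{J}$ have no higher cohomology for $a\geq1$. By Mumford's regularity theorem \cite[Theorem 1.8.5]{Laz}, the one with $a=5$ is globally generated. Finally $K_{X^m}\subset\mathcal{H}^2$, with equality on $Y^m$. Take $k=k_1+62$, choosing $k_1$ so that $12\mid k$.
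\end{proof}

Let $\rho$ be the distance for the metric of curvature $-1$ on the \emph{compact} curve $X$. Let $\omega_X$ be the corresponding form, normalized like $\omega$. The next lemma is close to \cite[\S3]{BT}.

\begin{lem}\label{metric}
 We have $\omega_X\leq\omega$ on $Y$, and $\omega_X\geq\frac34\omega$ where $y\leq y_0$. The injectivity radius of $X$ is at least $\frac12\log p$.
\end{lem}
\begin{proof}
 The first inequality is the Schwarz--Pick lemma. For the second, on the part $y\geq y_0$ of each cusp disc replace $|d\tau|/y$ by
 \[ \frac{4\pi}{\sqrt3\,p}\cdot\frac{|d\tau|}{\sinh(2\pi(y-b)/p)},\qquad\text{where }\coth\frac{2\pi(y_0-b)}{p}=2. \]
 The values and first derivatives match at $y_0$, and the new metric is smooth at the cusp, of curvature $-\frac34$. We obtain a $C^{1,1}$ metric on $X$ of curvature at most $-\frac34$, and Ahlfors' lemma gives the claim.

 Consider a loop which is not contractible in $X$. If it stays in $\{y<y_0\}$, it corresponds to an element of $\Gamma(p)$ with $|\mathrm{trace}|\geq p-2$. Otherwise it crosses $\{1<y<y_0\}$ twice. In both cases its part in $\{y<y_0\}$ has length at least $2\log y_0$ in $Y$. Its length in $X$ is therefore at least $\sqrt3\log y_0\geq\log p$.
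\end{proof}

We next construct a potential of Hwang--To type for the diagonal and its conjugate. For $\tau\in\C\smallsetminus\R$ and $\tau'\in\uhp$, consider the images in $X$ of $\tau'$ and of whichever of $\tau,\bar\tau$ lies in $\uhp$. We also write $\rho$ for the distance between these two points.

\begin{lem}\label{psi}
 For $4\leq R\leq\frac13\log p$ there is a continuous function $\psi_R:(\C\smallsetminus\R)\times\uhp\to[-\infty,0]$, invariant under $\Gamma(p)$ in each variable, such that:
 \begin{enumerate}
  \item $\psi_R=0$ where $\rho\geq R$, and $\ddb\psi_R\geq-O(e^{-R/4})\,\Omega$ everywhere;
  \item $\ddb\psi_R\gg e^{-\rho/4}\,\Omega$ where $\rho<R-3$ and both points have $y<y_0$;
  \item $\psi_R$ is finite except where $\tau\in\uhp$ and $\rho=0$, and there $\psi_R=2\log\rho+O(1)$ locally.
 \end{enumerate}
\end{lem}
\begin{proof}
 Where $\rho<\frac12\log p$, lift the two points to the universal cover of $X$, another copy of $\uhp$, keeping their distance. Conjugate the first lift if $\tau\notin\uhp$. This gives holomorphic coordinates $z\in\C\smallsetminus\R$ and $w\in\uhp$. Put
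 \[ u:=\log\frac{|z-w|^2}{4\,|\im z|\,\im w}, \]
 so that $e^u$ is $\sinh^2(\rho/2)$ if $\tau\in\uhp$, and $\cosh^2(\rho/2)$ otherwise. Let $\Omega_X$ be the sum of the two pullbacks of $\omega_X$. We have $|2\im z|^2|\partial_zu|^2=|w-\bar z|^2/|w-z|^2=1\pm e^{-u}$, and likewise for $w$. Hence, away from $z=w$,
 \[ \ddb u=\Omega_X,\qquad i\partial u\wedge\bar\partial u\leq2(1+e^{-u})\,\Omega_X. \]
 Let $\Theta(u):=-\int_u^\infty(1+e^x)^{-1/4}dx$. Then $\Theta''=-\Theta'/(4(1+e^{-u}))$, so
 \[ \ddb\,\Theta(u)\geq\tfrac12(1+e^u)^{-1/4}\,\Omega_X. \]
 This persists across $z=w$, where $\Theta(u)=u+O(1)$. Put $\psi_R:=\eta(R-1-u)\Theta(u)$, extended by zero. The cutoff varies only where $R-3\leq u\leq R-2$, and there $\Theta,\Theta',\Theta''$ are $O(e^{-R/4})$. Since $u\leq\rho$, and $u\geq\rho-2$ for $\rho\geq2$, the claims follow from Lemma \ref{metric}.
\end{proof}

The overlap between tubes of radius $r$ around the graphs $\mathcal{D}_g$ is measured by
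\[ \nu(z):=\#\{g\in G~|~\rho(z_1,gz_1)\leq2r,\ \rho(z_2,g^*z_2)\leq2r\}\qquad(z\in Y^2). \]
Lift $z$ to $(\tau_1,\tau_2)\in\uhp^2$. For a compatible pair $\mathbf{v}$, put
\[ H_{\mathbf{v}}:=\big(y_{v_1}(\tau_1)^{-1}+y_{v_2}(\tau_2)^{-1}\big)^{-1}. \]
Write $\tau_i=\alpha_i\tau_i^0$ with $\alpha_i\in\SL_2(\Z)$ and $\tau_i^0\in\FD$. Passing to the \emph{reduced coordinates} $\tau_i^0$ replaces $\vartheta$ by $\vartheta_0:=\alpha_2^{-1}\vartheta\alpha_1$. Call $z$ \emph{$L$-modular} if $y(z_1),y(z_2)\leq L$ and, for some such choice, a nonzero multiple of $\vartheta_0$ is the reduction of an integer matrix with entries at most $L$ in absolute value. We will use the following remark twice.

\begin{itemize}[leftmargin=2em]
 \item[$(*)$] Suppose $\vartheta_0$ spans the solutions modulo $p$ of a homogeneous linear system whose coefficients are integers of size $T^{O(1)}$. Then it is proportional to the reduction of an integer matrix with entries of size $T^{O(1)}$.
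\end{itemize}
To see this, choose three equations that are independent modulo $p$ and take their signed $3\times3$ minors.

\begin{lem}[Overlap lemma]\label{overlap}
 There is $B=T^{O(1)}$, with $B\geq T$, such that every $z\in Y^2$ satisfies one of the following:
 \begin{enumerate}
  \item $\nu(z)\ll r$;
  \item $H_{\mathbf{v}}\geq1/B$ and $\nu(z)\leq BH_{\mathbf{v}}^{s}$ for some compatible pair $\mathbf{v}$;
  \item $z$ is $B$-modular and $\nu(z)\leq B$.
 \end{enumerate}
\end{lem}
\begin{proof}
 We work in reduced coordinates. Consider first one factor, and suppose $\rho(z_1,gz_1)\leq2r$. By Lemma \ref{metric}, $\log\min\{y,y_0\}$ varies by less than $3r$ along a shortest path from $z_1$ to $gz_1$. If $y(z_1)>T^3$, the path stays in one cusp disc, so $g$ fixes that cusp. If $y(z_1)\leq y_0T^{-3}$, then $g$ lifts to $\gamma\in\SL_2(\Z)$ moving $\tau_1^0$ by a distance at most $3r$ in $\uhp$. This $\gamma$ has entries of size $T^{O(1)}$ when $y(z_1)\leq T^3$. Otherwise it is a translation by at most $T^{O(1)}y(z_1)$. The same applies to $z_2$ and $g^*$, so
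 \begin{equation}\label{nub}
  \nu(z)\leq T^{O(1)}\min\{y(z_1),y(z_2),p\}.
 \end{equation}

 Suppose that some $g$ counted by $\nu(z)$ has order $p$. Then it fixes, modulo $p$, a primitive vector $v_1$ with $y_{v_1}(\tau_1)\geq T^{-O(1)}y(z_1)$. This is clear if $y(z_1)>T^3$. Otherwise the trace of $\gamma$ is small and $\equiv\pm2\pmod p$, so $\gamma$ is parabolic, and its fixed vector has entries of size $T^{O(1)}$. In the same way $g^*$ gives $v_2$, and $\mathbf{v}=(v_1,v_2)$ is compatible. Hence $H_{\mathbf{v}}\geq T^{-O(1)}\min_iy(z_i)$. Since $\min\{H,p\}\leq eH^s$ for all $H>0$, (ii) follows from \eqref{nub}.

 Now suppose that no such $g$ has order $p$, and that $\nu(z)>1$. Then $y(z_1),y(z_2)\leq T^3$. Each $g$ counted by $\nu(z)$ gives lifts $\gamma_g$ of $g$ and $\beta_g$ of $g^*$ with entries of size $T^{O(1)}$. We choose their signs so that $\beta_g\vartheta_0\equiv\vartheta_0\gamma_g\pmod p$.

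 If the $\gamma_g$ commute, they lie in a cyclic subgroup of $\mathrm{PSL}_2(\Z)$, which is finite or hyperbolic. Hyperbolic elements have translation length greater than $1$, so (i) holds. If two of the $\gamma_g$ do not commute, then they do not commute modulo $p$, because their entries are small. Their common centralizer in $\mathrm{M}_2(\F_p)$ then consists of the scalars. So $\vartheta_0$ spans the solutions $A$ of the system $\beta_gA\equiv A\gamma_g$, and (iii) follows from $(*)$ and \eqref{nub}.
\end{proof}

The next lemma supplies enough curvature to absorb this overlap.

\begin{lem}\label{chi}
 There is a continuous function $\chi:Y^2\to[-\infty,0]$, finite at all non-exceptional points, such that
 \[ \ddb\chi\geq\big(\nu-O(r)\big)\,\Omega, \]
 and such that $\chi\leq-TH_{\mathbf{v}}$ wherever $H_{\mathbf{v}}\geq1$, for every compatible pair $\mathbf{v}$.
\end{lem}
\begin{proof}
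 Put $\Lambda:=B^5$ and
 \[ \chi_1:=-\Lambda\sum_{\mathbf{v}}\eta(\Lambda H_{\mathbf{v}})\big(H_{\mathbf{v}}+H_{\mathbf{v}}^s\big)-\sum_{i=1}^2\sum_{v}\eta(y_v(\tau_i))\,y_v(\tau_i)^s, \]
 where $\mathbf{v}$ runs over compatible pairs and $v$ over primitive vectors. The sums are locally finite. So $\chi_1\leq0$ is a smooth function on $Y^2$, and $\chi_1\leq-TH_{\mathbf{v}}$ where $H_{\mathbf{v}}\geq1$.

 \step{1} \emph{The curvature of each term.} Fix $\mathbf{v}$, and write $y_i=y_{v_i}(\tau_i)$, $H=H_{\mathbf{v}}$ and $w_i=H/y_i$, so that $w_1+w_2=1$. The Hessian of $H^s$ as a function of $(y_1,y_2)$, evaluated on the vector $(x_1y_1,x_2y_2)$, is
 \[ sH^s\Big((1+s)\big(\textstyle\sum w_ix_i\big)^2-2\sum w_ix_i^2\Big)\leq-s(1-s)H^s\sum w_ix_i^2. \]
 The same formula with $s=1$ shows that $H$ is concave. Hence
 \begin{equation}\label{hess}
  \ddb(-H-H^s)\geq\frac{H^s}{2\log p}\sum_i\frac{H}{y_i}\,\omega_i.
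 \end{equation}
 The cutoff varies only where $1\leq\Lambda H\leq2$. The quantities $y_i\partial_iH$ and $y_iy_l\partial_i\partial_lH$ are $O(H)$, and $\Lambda^{1-s}\leq e$. So in that range the term of $\chi_1$ indexed by $\mathbf{v}$ has $\ddb\geq-O(1)\,\Omega$.

 In the last sum, at most one $v$ contributes for each $i$, by \eqref{ford}. Its contribution to $\ddb\chi_1$ is at least
 \begin{equation}\label{eis}
  \sum_i\Big(\frac{y(z_i)^s}{2\log p}-O(1)\Big)\omega_i.
 \end{equation}
 In case (ii) of Lemma \ref{overlap}, separating the cases $H/y_i\geq B^{-3}$ and $H/y_i<B^{-3}$ gives
 \[ \nu(z)\leq BH^s\leq B^4H^s\frac{H}{y_i}+B^{-1}y(z_i)^s\qquad(i=1,2). \]
 Here $H\geq2/\Lambda$ and $B\geq2\log p$. So $\Lambda$ times \eqref{hess}, together with \eqref{eis}, is at least $(\nu(z)-O(1))\,\Omega$.

 \step{2} \emph{The number of terms.} Call $\mathbf{v}$ \emph{active} at $z$ if $H_{\mathbf{v}}\geq1/\Lambda$. By \eqref{ford}, two distinct vectors with $y_v(\tau_i)\geq1/\Lambda$ have determinant at most $\Lambda<p$ in absolute value, so they are not proportional modulo $p$. By compatibility, distinct active pairs therefore have non-proportional first components and non-proportional second components.

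 Suppose that at least three pairs are active. Then $y(z_i)\leq\Lambda$ by \eqref{ford}. In reduced coordinates the active vectors have entries of size $T^{O(1)}$, so there are at most $T^{O(1)}$ active pairs. An endomorphism of $\F_p^2$ preserving three lines is scalar. Hence $\vartheta_0$ spans the solutions $A$ of the equations $\det(Av_1,v_2)\equiv0$ for active $\mathbf{v}$. By $(*)$, $z$ is $T^{O(1)}$-modular.

 Combining this with step 1 and Lemma \ref{overlap}, we find $L=T^{O(1)}$, with $L\geq T$, such that
 \begin{equation}\label{chi1}
  \ddb\chi_1\geq\big(\nu-O(r)-L\cdot\mathbf{1}_{L\text{-modular}}\big)\,\Omega.
 \end{equation}

 \step{3} \emph{The modular points.} Let $\mathcal{A}$ be the set of integer matrices $A$ with $0<|\det A|\leq2L^2$ whose reduction lies in $\F_p^\times\vartheta$. It is stable under multiplication by $\Gamma(p)$ on either side. Each coset $\SL_2(\Z)A$ contains at most two cosets of $\Gamma(p)$ lying in $\mathcal{A}$, so $|\Gamma(p)\backslash\mathcal{A}|\ll L^4$. For constants $c_1,c_2$ to be chosen, put $R:=c_2\log L$ and
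 \[ \chi_2:=L^{c_1}\sum_{A\in\Gamma(p)\backslash\mathcal{A}}\psi_R(A\tau_1,\tau_2). \]
 This is a non-positive function on $Y^2$. It is infinite only at exceptional points, since $2L^2<p$.

 Let $z$ be $L$-modular, with small integer matrix $A_0$. Then $A=\alpha_2A_0\alpha_1^{-1}$ lies in $\mathcal{A}$. The distance in $\uhp$ from $\tau_2$ to $A\tau_1$, or to its conjugate, is $O(\log L)$. So both points have $y\leq L^{O(1)}<y_0$. If $c_2$ is large, Lemma \ref{psi} (ii) shows that this term of the sum has $\ddb\geq L^{-c_3}\Omega$ near $z$, with $c_3$ independent of $c_2$. Take $c_1=c_3+1$. By Lemma \ref{psi} (i), all the terms together lose at most $O(L^{c_1+4-c_2/4})\,\Omega$, which is at most $\Omega$ for large $c_2$. Thus
 \[ \ddb\chi_2\geq\big(L\cdot\mathbf{1}_{L\text{-modular}}-1\big)\,\Omega, \]
 and by \eqref{chi1} we may take $\chi=\chi_1+\chi_2$.
\end{proof}

\subsection{Proofs of Propositions \ref{Pcusp} and \ref{Pdiag}}
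\begin{proof}[Proof of Proposition \ref{Pcusp}]
 Apply Lemma \ref{L2} to $\varphi=\chi/r$ and $x=P$. Near the corner given by $\mathbf{v}$ we have $H_{\mathbf{v}}\geq\frac12\min_iy_{v_i}$ and $|t_i|=e^{-2\pi y_{v_i}/p}$, so
 \[ e^{-\varphi}\geq\max\{|t_1|,|t_2|\}^{-pT/(4\pi r)}. \]
 Integrability forces $f$ to vanish there to order greater than $pT/(8\pi r)-2\geq pM$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pdiag}]
 For $(z,w)\in Y^2\times Y^2$, put
 \[ \varphi(z,w):=\frac{\chi(z)+\chi(w)}{r}+(M+2)\sum_{\substack{g\in G\\ gP\neq P'}}\max\big\{\psi_r(gz_1,w_1),\ \psi_r(g^*z_2,w_2)\big\}. \]
 This is non-positive, continuous, and finite at $(P,P')$. Each maximum has $\ddb\geq-O(T^{-1/4})\,\Omega$, and is supported where $\rho(gz_1,w_1)\leq r$ and $\rho(g^*z_2,w_2)\leq r$. If $g$ and $g_0$ both satisfy these two conditions, then $g_0^{-1}g$ is counted by $\nu(z)$, and $gg_0^{-1}$ by $\nu(w)$. So at most $\min\{\nu(z),\nu(w)\}$ of the supports contain $(z,w)$.

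 Since $M=\lceil T^{1/5}\rceil$, we have $(M+2)\,O(T^{-1/4})\leq1/r$ for large $p$. Lemma \ref{chi} now gives $\ddb\varphi\geq-O(1)\,\Omega$, so Lemma \ref{L2} applies. Let $gP\neq P'$. Near a point of $\mathcal{D}_g\cap Y^4$, the function $e^{-\varphi}$ is at least a positive multiple of $\mathrm{dist}(\cdot,\mathcal{D}_g)^{-2(M+2)}$. As $\mathcal{D}_g$ has codimension $2$, the form $f$ vanishes along it to order greater than $M$.
\end{proof}

\section{From modular forms to ramified primes}\label{secar}
We now prove Theorem \ref{thmdisc}. We first arrange that the forms of section \ref{secan} have integral coefficients of controlled size.

\subsection{Integral forms}
Let $\Delta$ be the normalized cusp form of weight $12$ and level one.

\begin{lem}\label{intg}
 In Proposition \ref{Pcusp} $(m=2)$ and Proposition \ref{Pdiag} $(m=4)$, we may choose the form $f$ so that its expansions at all $m$-tuples of cusps have coefficients in $\Z[\zeta]$, and so that $\Psi:=f/\prod_i\Delta(\tau_i)^{k/12}$ is a regular function on $\mathcal{Y}^m$ with
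 \begin{equation}\label{triv}
  |\Psi(x)|_w\leq c_w\prod_{i=1}^m\max\{1,|j(x_i)|_w\}^{k/12}\qquad\big(x\in Y^m(\Qb)\big).
 \end{equation}
 Here $c_w=1$ at finite places, and $\log c_w\leq p^{O(1)}$ at archimedean places.
\end{lem}
\begin{proof}
 By subsection \ref{ssint}, $f$ is a linear combination of the $p^{O(1)}$ products of monomials of degree $k$ in the $e_a(\tau_i)$, with one monomial for each $i$. We claim that the vanishing conditions amount to $p^{O(1)}$ homogeneous linear equations for the coefficients of this combination, whose own coefficients lie in $\Z[\zeta]$ and have all conjugates at most $\exp(p^{O(1)})$.

 For the corners this is clear from the $t$-expansions. For $\mathcal{D}_g$, translate the last two variables by $g$. This permutes the $e_a$ and moves $\mathcal{D}_g$ to the diagonal. Apply $(t_3\partial_{t_3})^{l_1}(t_4\partial_{t_4})^{l_2}$ with $l_1+l_2<M$, and restrict to the diagonal. If all the restrictions of lower order vanish, the result is a modular form on $X^2$ of weights $(2k+2l_1,2k+2l_2)$. These weights are at most $p$, and the bundle of weight one forms on $X$ has degree less than $p^3$. So the form is zero as soon as its coefficients of degree at most $p^4$ in each variable vanish. This proves the claim.

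 By Cramer's rule, the solutions are spanned by vectors over $\Z[\zeta]$ with all conjugates at most $\exp(p^{O(1)})$. One of them gives a form which is nonzero at the prescribed point.

 It remains to bound a function $u$ of the shape (monomial of degree $k$)$/\Delta^{k/12}$. From the $t$-expansions, the coefficient of $Z^{|G|-l}$ in $\prod_{g\in G}(Z-u\circ g)$ is a polynomial in $j$ over $\Z[\zeta]$ of degree at most $lk/12$. So $u$ is regular on $\mathcal{Y}$, and $|u|_w\leq\max\{1,|j|_w\}^{k/12}$ at finite places. Every conjugate of a value of $u$ is the value of another such function at a point of $\FD$ with the conjugate $j$-invariant. On $\FD$ we have $|e_a|\ll p^3$ and $|\Delta|^{-1}\ll\max\{1,|j|\}$, which gives the archimedean bound.
\end{proof}

Suppose that $\Psi(x)\neq0$, and that \eqref{triv} holds at the finite places with an extra factor $e^{-b(w)}$ on the right. Then the product formula gives
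\begin{equation}\label{pf}
 \int b(w)\,dw\leq\frac{k}{12}\sum_{i=1}^m\hei(j(x_i))+p^{O(1)}.
\end{equation}

\subsection{Proof of Theorem \ref{thmdisc}}
Replacing $F$ by $F(E[2])$ multiplies $n$ by at most $6$, so we may assume that $\lambda\in F$. Put $h:=\hei(j)+\hei(j')$.

The given isomorphism $\phi:E[p]\to E'[p]$ raises the Weil pairing to some power $\epsilon\in\F_p^\times$. A basis $(a,b)$ of $E[p]$ with pairing $\zeta$ determines the point
\[ P=(P_1,P_2):=\big((E,a,b),\ (E',\phi a,\epsilon^{-1}\phi b)\big)\in Y^2(\Qb). \]
As the basis varies, $P$ runs through one orbit $O$ of the action \eqref{act}, for a matrix $\vartheta$ depending only on $\epsilon$. For each embedding $\pi:F\to\Qb$, the conjugate of $(E,E',\phi)$ has the same $\epsilon$ and gives an orbit $O_\pi$. An element $\iota\in\Gal(\Qb/\Q(\zeta))$ maps $O$ onto $O_{\iota|_F}$. No point of these orbits is exceptional. Fix $P\in O$.

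Let $S_1$ be the set of primes $\ell\nmid2p$ lying below a place where $j$ or $j'$ is not integral. Let $S_2$ be the set of the other primes $\ell\nmid2p$ that ramify in $\Q(\lambda)$. At an odd place where $j$ is integral, $\lambda$ and $1-\lambda$ are units. Hence
\[ \mathcal{R}(\lambda)\leq\log2p+\sum_{\ell\in S_1}\log\ell+\sum_{\ell\in S_2}\log\ell. \]
We will use the fact that, at a place of potentially good reduction not above $p$, inertia acts on the $p$-torsion through a group of order dividing $24$ \cite{ST}.

\step{1} $\displaystyle\sum_{\ell\in S_1}\log\ell\ll n\big(h/M+p^{O(1)}\big)$.

\smallskip
Take $\Psi$ from Proposition \ref{Pcusp} and Lemma \ref{intg}, with $\Psi(P)\neq0$. For $\ell\in S_1$, choose a place $v\mid\ell$ of $F$ where one of the invariants, say $j$, is not integral. If $p$ divides $\mathrm{ord}_v(j)$, then $v$ contributes at least $(p/n)\log\ell$ to $h$. Such primes therefore contribute at most $nh/p$ to the sum.

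Suppose that $p\nmid\mathrm{ord}_v(j)$, and let $w\mid v$. The point $P_1$ is obtained $w$-adically by substituting a $p$-th root $t_1$ of the Tate parameter of $E$ into the $t$-expansions at some cusp $c_1$. There is an element $\iota$ of the inertia group of $w$ over $F$ with $\iota t_1=\zeta t_1$. Then $\iota P_1=gP_1$ for some $g\neq1$ fixing $c_1$. In particular $\iota^{24}$ acts nontrivially on $E[p]\simeq E'[p]$, so $j'$ is not integral at $v$ either.

Thus $P_2$ comes in the same way from a cusp $c_2$ and a root $t_2$. The element $\iota$ multiplies $t_2$ by a power of $\zeta$, so it moves $P_2$ by an element of the stabilizer of $c_2$. Now $\iota P\in O$, and $G$ acts freely on the fibres above $j$ and $j'$. So that element is $g^*$, and $(c_1,c_2)$ is a corner.

At this corner, the expansion of $\Psi$ is $(t_1t_2)^{-pk/12}$ times an integral power series of order at least $pM$. We have $|t_1|_w^p=|j|_w^{-1}$ and $|t_2|_w^p=|j'|_w^{-1}$, and both are at most $\ell^{-1/e_v}$, where $e_v$ is the ramification index of $v$. So we may take $b(w)=(M/e_v)\log\ell$. The places above $v$ have mass at least $e_v/n$, and step 1 follows from \eqref{pf}.

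\step{2} $\displaystyle\sum_{\ell\in S_2}\log\ell\ll n^5\big(h/M+p^{O(1)}\big)$.

\smallskip
Let $\pi:F\to\Qb$ be an embedding with $\pi\lambda\neq\lambda$. Let $S_\pi$ be the set of $\ell\in S_2$ such that $\pi=\iota|_F$ for some $\iota$ in the inertia group over $\Q$ of some place $w\mid\ell$. There are fewer than $n$ sets $S_\pi$, and they cover $S_2$. Fix $\pi$ and $P'\in O_\pi$. Take $\Psi$ from Proposition \ref{Pdiag} and Lemma \ref{intg}, with $\Psi(P,P')\neq0$.

Let $\ell\in S_\pi$. Conjugating $\iota$ by $\Gal(\Qb/F\pi(F))$, we see that a suitable $\iota$ exists for every $w$ above a certain place of $F\pi(F)$. These $w$ have mass at least $n^{-2}$. Fix one of them. Since $\ell\notin S_1$, the points $P$ and $P'$ extend to $w$-integral points of $\mathcal{Y}^2$. As $\iota$ fixes $\zeta$, we have $\iota P\in O_\pi$, so $P'=g\,\iota P$ for some $g\in G$. Inertia acts trivially on reductions, and therefore
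\[ P'\equiv gP\pmod w. \]
Moreover $P'\neq gP$. Otherwise $\iota$ would fix $P_1$, and so would act on the fibre of the universal elliptic curve at $P_1$. That fibre has good reduction and $\ell$ is odd, so $\iota$ would fix its $2$-torsion, and hence $\lambda$.

It follows that $\Psi$ vanishes to order at least $M$ along $\mathcal{D}_g$. Let $I$ be the ideal of the graph of $g$ in $\mathcal{Y}^4$. This graph is smooth over $\Z[\zeta,1/p]$, so $\mathcal{O}/I^M$ is flat over that ring, and thus $\Psi\in I^M$. The point $(P,P')$ is defined over the compositum of $F(E[p])$ and its conjugate under $\pi$, whose ramification index over $\Q$ at $w$ is at most $(24n)^2$. Consequently
\[ |\Psi(P,P')|_w\leq\ell^{-M/(24n)^2}. \]
Now \eqref{pf} gives $\sum_{\ell\in S_\pi}\log\ell\ll n^4(h/M+p^{O(1)})$, and summing over $\pi$ proves step 2.

\medskip
Since $M\geq p^\delta$, the two steps prove the theorem.\hfill$\square$

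\section{Estimating isogenies with \texorpdfstring{$abc$}{abc}}

\subsection{Proof of Theorem \ref{thmiso}}
Let $F$ be the given field, and let $N$ be the least degree of an isogeny $E\to E'$ over $\Qb$. All such isogenies are defined over $F(E[3],E'[3])$ \cite{Sil}. After an extension of bounded degree, we may therefore assume that they are defined over $F$. Put $\sigma=\sigma(E)$ and $h=1+\hei(j(E))$. By \cite{Paz}, we have $\hei(j(E'))\ll h+\log N$.

The field $K=\Q(\lambda)$ has degree at most $6n$. The exponent of the different at a place above $\ell$ with ramification index $e$ is less than $e(1+\mathrm{ord}_\ell(e))$. Hence
\[ \mathcal{N}_K([\lambda:1-\lambda:-1])+\log(\rtd_K)\ll n\,\mathcal{R}(\lambda). \]
Since $j$ is a rational function of $\lambda$ of degree $6$, the definition of $\sigma$ gives
\begin{equation}\label{hR}
 h\ll(1+\sigma)\big(1+n\,\mathcal{R}(\lambda)\big).
\end{equation}

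Let $U:=2n(1+\sigma)\log3N$, and let $c$ be a large absolute constant. By Chebyshev's estimates, the product of the primes in $[U^c,2U^c]$ exceeds $N$, so one of them, $p$, does not divide $N$. If $N<p$, then $N\leq2U^c$. Otherwise Theorem \ref{thmdisc} applies, because an isogeny of degree $N$ identifies $E[p]$ with $E'[p]$. Together with \eqref{hR}, it yields
\[ h\ll(1+\sigma)\,n^6\big(p^{-\delta}(h+\log N)+p^C\big). \]
For large $c$, the term in $h$ on the right is absorbed by the left, so $h\leq U^{O(1)}$. Then \eqref{mw} gives $N\leq U^{O(1)}$. In both cases
\[ N\leq\big(2n(1+\sigma)\log3N\big)^{O(1)}, \]
and the theorem follows.\hfill$\square$

\subsection{Proof of Corollary \ref{MC1}}
Conjecture \ref{abc} gives $\sigma(E)\leq A$ for all $E$. A non-CM point of $Y_0(N)$ of degree $n$ gives curves $E$, $E'$ with models over a field of degree $n$. The group $\mathrm{Hom}_{\Qb}(E,E')$ is generated by a cyclic isogeny of degree $N$, so $N$ is the least degree of an isogeny. Theorem \ref{thmiso} gives $N\ll n^\kappa$, which is (i). The map $X_0(N)\to X_0^*(N)$ has degree $N^{o(1)}$, so (iii) follows from (i).

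For (ii), we use a theorem of Habegger and Pila \cite[Theorem 1.2]{HP16}. It deduces the Zilber--Pink conjecture for $Y(1)^m$ over $\C$ from two hypotheses. The first, Weak Complex Ax, was proved by Pila and Tsimerman \cite{PT}. The second, Large Galois Orbits, concerns certain points $x$ of a subvariety defined over a finitely generated field $K\subset\C$. It asks that the complexity of the smallest special subvariety containing $x$ be at most $(2[K(x):K])^{\kappa'}$, with $\kappa'$ independent of $x$. This complexity is the maximum of the absolute discriminants of the CM coordinates of $x$, and of the degrees $N$ of the cyclic isogenies linking its other coordinates.

We prove this bound for all $x\in Y(1)^m(\overline K)$. Let $K$ be finite over the purely transcendental field $\Q(t_1,\dots,t_l)$, and put $d=[K(x):\Q(t_1,\dots,t_l)]$. Algebraic coordinates of $x$ generate a number field of degree at most $d$. So Siegel's class number bound deals with the CM coordinates, and (i) deals with pairs of algebraic non-CM coordinates.

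Suppose finally that $x_1$ is transcendental and linked to $x_2$ by a cyclic isogeny of degree $N$. Choose a normal variety with function field $K(x)$, finite of degree $d$ over an open subset of $\mathbb{A}^l_\Q$, on which $x_1$ and $x_2$ are regular. Its points above rational points are Zariski dense and have degree at most $d$, so $x_1$ takes infinitely many values on them. Only finitely many singular moduli have degree at most $d$. Hence some specialization of $(x_1,x_2)$ is a non-CM pair of degree at most $d$, still linked by a cyclic isogeny of degree $N$. As in (i), $N\ll d^\kappa$.\hfill$\square$

\subsection{Proof of Corollary \ref{MC2}}
The hypothesis bounds $\sigma(E)$ for curves over fields of degree at most $d$, so (i) follows from Theorem \ref{thmiso} as above. For (ii), apply Theorem \ref{thmdisc} and \eqref{hR} to each of the two curves. This gives
\[ \hei(j)+\hei(j')\ll_d p^{-\delta}\big(\hei(j)+\hei(j')\big)+p^C. \]
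For $p$ large in terms of $d$ the heights are therefore $\ll_dp^C$, and Northcott's theorem completes the proof.\hfill$\square$

\end{document}
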